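\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Thm}[subsubsection]{Theorem}
\newtheorem{Pp}[subsubsection]{Proposition}
\newtheorem{Lm}[subsubsection]{Lemma}
\newtheorem{Cor}[subsubsection]{Corollary}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{Rem}[subsubsection]{Remark}

\newcommand{\ssec}{\subsection}
\newcommand{\sssec}{\subsubsection}
\newcommand{\on}{\operatorname}
\newcommand{\Bun}{\on{Bun}}
\newcommand{\Shv}{\on{Shv}}
\newcommand{\Nilp}{\on{Nilp}}
\newcommand{\Gr}{\on{Gr}}
\newcommand{\Res}{\on{Res}}
\newcommand{\Ad}{\on{Ad}}
\newcommand{\IC}{\on{IC}}
\newcommand{\Rep}{\on{Rep}}
\newcommand{\Spec}{\on{Spec}}
\newcommand{\GSp}{\on{GSp}}
\newcommand{\GL}{\on{GL}}
\newcommand{\pr}{\on{pr}}
\newcommand{\RG}{\on{R\Gamma}}
\renewcommand{\H}{\on{H}}
\renewcommand{\AA}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Qlb}{\bar{\mathbb Q}_\ell}
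\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cW}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fm}{\mathfrak m}
\newcommand{\step}[1]{\smallskip\noindent{\bf Step #1.}}

\begin{document}

\title[Automorphic sheaves in small characteristic]{Automorphic sheaves for $\GSp_4$ and other groups in small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group and $X$ a smooth projective curve over an algebraically closed field of characteristic $p>0$. Assume that $p$ is not a torsion prime for the root system of $\check G$. We show that every $\check G$-local system on $X$ is the eigenvalue of a nonzero Hecke eigen-sheaf, which can be taken perverse if the local system is irreducible. For $G=\GSp_4$ every $p$ is allowed, including $p=2$. We also show, for all $G$ and $p$, that Hecke eigen-sheaves have nilpotent singular support.
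\end{abstract}
\maketitle

\section{Introduction}

\ssec{} Fix an algebraically closed field $k$ of characteristic $p>0$, a smooth projective connected curve $X$ and a connected reductive group $G$ over $k$. This paper has two aims:
\begin{itemize}
\item[i)] To attach a nonzero Hecke eigen-sheaf to every $\check G$-local system on $X$, for all good primes $p$ and for some bad ones. For $\GSp_4$ no restriction on $p$ remains.
\item[ii)] To prove, with no assumption on $G$ or $p$, that the singular support of a Hecke eigen-sheaf is nilpotent.
\end{itemize}

\sssec{} For irreducible local systems and $G=\GL_n$ the eigen-sheaves were constructed in \cite{FGV, Ga}. For $G=\GSp_4$ Lysenko obtained a nonzero Hecke eigen-complex by theta-lifting, assuming that $p>2$ and that the associated rank 4 local system is irreducible (\cite{L1}, Theorem~3.3.4, and \cite{L2}).

Gaitsgory and Raskin \cite{GR} treated general $G$ by specialization from characteristic zero. They proved the restricted geometric Langlands equivalence over a union of connected components of the stack of local systems, and left open whether some components are missing. The recent preprint \cite{OAI} shows that none is missing, and so produces an eigen-sheaf for every local system. This is the strongest earlier result known to us.

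Both \cite{GR} and \cite{OAI} assume the Lie-theoretic hypotheses of (\cite{AGKRRV}, Sections~14.4.1 and D.1.1). These hypotheses force $p$ to be prime to the order of the Weyl group $W$, see Lemma~\ref{Lm_hyp}. The nilpotence of the singular support, conjectured by Laumon, is established in (\cite{AGKRRV}, Theorem~14.4.3) under the same restriction.

Our results concern the primes dividing $|W|$. Theorem~\ref{Thm_main} covers, for example, $\GSp_4$ and $\on{SO}_{2n+1}$ for $p=2$, all classical groups for all odd $p$, $G_2$ for $p=3$, and $E_8$ for $p=7$. The torsion primes of the root system of $\check G$ remain open.

\sssec{} As in \cite{GR}, our sheaf is the complex of nearby cycles of an eigen-sheaf in characteristic zero. The problem is to show that it does not vanish. The use of a moving Hecke modification to detect a non-nilpotent covector comes from (\cite{AGKRRV}, Section~20). It was first applied to this problem, with a pair of opposite modifications, in \cite{OAI}. That proof needs the centralizers of semisimple elements of the Lie algebra to be Levi subgroups. It also needs a dimension bound for the whole global nilpotent cone.

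We use neither. In place of a transversal zero of a section on a Schubert cell, we use a projective piece of an affine Springer fibre with nonzero localized Euler class. In place of the global dimension bound, we use a statement about vanishing cycles which requires the bound only near one point, the Kostant point. The role of this point in characteristic zero was established in \cite{FR, NT}.

The combination of dilatations with the Fourier transform is borrowed from the ramification theory of Abbes and Saito \cite{AS}. The principle that a sheaf becomes locally acyclic after altering the base goes back to Orgogozo \cite{Or}; we use it in the form provided by \cite{HS}.

\sssec{Organization} Section~\ref{Sect_results} contains the statements, and Section~\ref{Sect_proofs} their proofs. Two computations with root systems are given in Appendix~\ref{App}.

\ssec{Notation}

\sssec{} Fix a prime $\ell\ne p$. For a scheme $Y$ of finite type over an algebraically closed field, $\Shv(Y)$ is the ind-completion of the category of constructible $\Qlb$-complexes. It is extended to stacks by descent (\cite{AGKRRV}, Section~1.1). An object of $\Shv(Y)$ with zero stalks at all closed points is zero, because the t-structure is separated and the cohomology sheaves are unions of constructible subsheaves. In particular, let $\nu$ be the projection of a vector bundle and $B$ an object constant on its closed fibres. Then $B\cong\nu^!\nu_!B$ is a pull-back.

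Perverse sheaves are constructible by convention. Tate twists are omitted, and ULA means universally locally acyclic. We write $\cL_\psi$ for a fixed nontrivial Artin--Schreier sheaf on $\AA^1_k$.

\sssec{} Choose opposite Borel subgroups of $G$ meeting in a torus $T$, with Lie algebras $\fb=\ft\oplus\fn$ and $\fb^-$. Choose Chevalley root vectors $e_\alpha\in\fg$. For a cocharacter $\mu$ of $T$, write $d\mu\in\ft$ for its derivative.

Let $E$ be a $\check G$-local system on $X$. It is {\it irreducible} if it has no reduction to a proper parabolic subgroup. An {\it $E$-Hecke eigen-sheaf} is an object $K\in\Shv(\Bun_G)$ with isomorphisms
$$
\H_G(V,K)\cong K\boxtimes E^V[\,|I|\,]\quad\mbox{on }\Bun_G\times X^I,\qquad V\in\Rep(\check G^I),
$$
compatible with the composition of Hecke functors and with maps of finite sets $I$. This includes the conditions of (\cite{L1}, Definition~2.1.1).

\sssec{} \label{Sect_Psi}
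Let $R$ be either the ring of Witt vectors of $k$ or the ring of power series over $k$ in one variable. Let $C$ be an algebraic closure of its fraction field, and $O$ the integral closure of $R$ in $C$. This is a valuation ring with maximal ideal $\fm$ and residue field $k$. Schemes over $O$ are separated and of finite presentation, and the subscripts $C$, $k$ denote their fibres.

Lift $X$ to a smooth projective curve $X_O$, taking the constant lift in the power series case. Lift $G$ to a split group. A local system $E$ on $X$ extends uniquely to $X_O$, and we write $E_C$ for its restriction to $X_C$. Since $\pi_1(X_C)\to\pi_1(X)$ is surjective, $E_C$ is irreducible if $E$ is.

We use the following facts from \cite{HS}, with $\ell$-adic or finite coefficients.
\begin{itemize}
\item[N1)] Over a valuation ring with algebraically closed fraction field, restriction to the generic fibre is an equivalence from ULA complexes to constructible ones. Its inverse is the direct image. If the generic fibre is perverse, so are all the fibres (Theorem~4.1 and Lemma~6.3).
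\item[N2)] Over a normal integral base, restriction to the generic fibre is fully faithful on ULA complexes with perverse fibres (Theorem~1.10).
\item[N3)] For finite coefficients, the category of ULA complexes commutes with filtered colimits of base rings (Section~3).
\end{itemize}
For an $O$-scheme $Y$, let $\Psi_Y:\Shv(Y_C)\to\Shv(Y_k)$ be the nearby cycles functor: extend by N1), then restrict to $Y_k$. It is continuous and perverse t-exact. There are natural maps $g^*\Psi\to\Psi g^*$ and $g_!\Psi\to\Psi g_!$. The first is invertible for $g$ smooth, so $\Psi$ is defined on stacks. The second is invertible for $g$ proper. If $A$ is ULA for $g:Y\to S$, then
\begin{equation}\label{proj}
\Psi_Y(A_C\otimes g^*B)\cong A_k\otimes g^*\Psi_S(B),
\end{equation}
cf. (\cite{GR}, Lemma~4.1.9).

\sssec{} An element of $\fg^*$ is {\it nilpotent} if, over an algebraically closed field, it vanishes on the Lie algebra of some Borel subgroup. A {\it chart} is a smooth map $U\to\Bun_G$ with $U$ an affine $O$-scheme. Write $P_y$ for the torsor at $y\in U$. The space $\H^0(X,\fg^*_{P_y}\otimes\Omega)$ of Higgs fields embeds in $T^*_yU$, the cotangent space relative to $O$. The Higgs fields all of whose values are nilpotent form a closed subset $\Nilp\subset T^*U$.

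Let $\chi\in\fg^*$ be equal to $1$ on $e_\alpha$ for $\alpha$ simple, and to zero on $\ft$ and on the other root spaces. Choose a square root of $\Omega$ on $X_O$, and let $P_0$ be the torsor induced from it by the sum $2\check\rho$ of the positive coroots. Then $\chi$ defines a nilpotent Higgs field on $P_0$. We call $(P_0,\chi)$ the {\it Kostant point}. It is defined over $O$.

\section{Main results}\label{Sect_results}

\ssec{Automorphic sheaves}

\sssec{} Consider the following condition.
\begin{itemize}
\item[(T)] $p>2$ if $G$ has a simple factor of type $C_n$ ($n\ge3$), $D_n$ ($n\ge4$) or $G_2$; $p>3$ if it has one of type $F_4$, $E_6$ or $E_7$; and $p>5$ if it has one of type $E_8$.
\end{itemize}
It says that $p$ is not a torsion prime for the root system of $\check G$. Equivalently, for each simple factor either $p$ is good, or $p=2$ and the type is $B_n$ ($n\ge 2$), or $p=3$ and the type is $G_2$. Nothing is assumed about the center or the fundamental group of $G$.

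\begin{Thm}\label{Thm_main}
Assume (T). For every $\check G$-local system $E$ on $X$ there is an $E$-Hecke eigen-sheaf $K\in\Shv(\Bun_G)$ which is nonzero on each connected component of $\Bun_G$. If $E$ is irreducible, $K$ may be taken to be a perverse sheaf.
\end{Thm}

\begin{Thm}\label{Thm_SS}
Let $G$ and $p$ be arbitrary. Every Hecke eigen-sheaf $K\in\Shv(\Bun_G)$ has nilpotent singular support. That is, on each chart, every perverse subsheaf of a perverse cohomology object of $K$ has singular support in $\Nilp_k$.
\end{Thm}

Since $\GSp_4$ is of type $B_2$, we obtain the following strengthening of (\cite{L1}, Theorem~3.3.4).

\begin{Cor}
Let $G=\GSp_4$ and let $p$ be any prime. View a $\check G$-local system as a rank 4 local system $E$ with a symplectic form valued in a rank one local system. It is the eigenvalue of a nonzero Hecke eigen-sheaf with nilpotent singular support. If $E$ has no nonzero isotropic local subsystem, in particular if $E$ is irreducible, the eigen-sheaf may be taken perverse. \qed
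\end{Cor}

\begin{Rem}
We do not compare this sheaf with the theta-lift of \cite{L1}, and we make no claim about its irreducibility.
\end{Rem}

\ssec{The input from characteristic zero} The next statement is a combination of known results.

\begin{Thm}[\cite{GR, FR}]\label{Thm_zero}
Let $C$ be of characteristic zero. There is an $E_C$-Hecke eigen-sheaf $F\in\Shv(\Bun_{G,C})$ with nilpotent singular support and with the following property. Some perverse cohomology object of $F$ contains a perverse sheaf $F_1$ whose singular support contains the Kostant point. If $E_C$ is irreducible, $F$ may be taken perverse.
\end{Thm}

Let us give the references. In characteristic zero the $\ell$-adic restricted Langlands functor is an equivalence (\cite{GR}, Theorem~1.3.9). Let $F$ correspond to the quasi-coherent skyscraper at $E_C$. It is an eigen-sheaf, and its first Whittaker coefficient is one-dimensional (\cite{GR}, Section~1.2). The category of sheaves with nilpotent singular support is compactly generated by constructible objects (\cite{GR}, Theorem~1.1.7).

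On this category the first Whittaker coefficient is continuous and t-exact up to a shift. On a perverse sheaf its dimension is the multiplicity, in the characteristic cycle, of the component of the nilpotent cone through the Kostant point (\cite{FR}, Theorem~D; see also \cite{NT}). This gives $F_1$. For the last claim see (\cite{FR}, Section~11) and (\cite{GLC}, Section~6). The statements on $D$-modules pass to $\ell$-adic sheaves by the Riemann--Hilbert correspondence and the comparison in (\cite{GR}, Section~2).

\ssec{Nearby cycles of eigen-sheaves}

\sssec{} Let $U$ be a smooth affine $O$-scheme and $f$ a function on it. For $c,\pi\in O$ with $\pi\ne0$, set
$$
U^{c,\pi}=\{(y,s)\in U\times\AA^1\mid f(y)=c+\pi s\}.
$$
Its generic fibre is $U_C$. If $\pi\in\fm$, its special fibre is $\{f=c\}_k\times\AA^1$.

\begin{Def}
Let $U'\subset U_k$ be open. A complex $A$ on $U_C$ is $f$-constant over $U'$ if, for all $c\in O$ and $0\ne\pi\in\fm$, the restriction of $\Psi_{U^{c,\pi}}(A)$ to $(U'\cap\{f=c\}_k)\times\AA^1$ is a pull-back from the first factor.
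\end{Def}

\begin{Pp}\label{Pp_A}
Let $G$ and $p$ be arbitrary. Let $E$ be a $\check G$-local system on $X$, and $F$ an $E_C$-Hecke eigen-sheaf on $\Bun_{G,C}$. For every chart $U$ and every function $f$ on $U$, the pull-back of $F$ to $U_C$ is $f$-constant over $\{u\in U_k\mid df_u\notin\Nilp\}$.
\end{Pp}

\begin{Pp}\label{Pp_B}
Let $U$ be a smooth affine $O$-scheme, $f$ a function on $U$, and $u\in U(k)$. Let $A$ be a complex on $U_C$, with coefficients in a finite field $\Lambda$ of characteristic $\ell$, such that $A[1]$ is perverse. Assume that
\begin{itemize}
\item[a)] $\Psi_U(A)=0$;
\item[b)] $A$ is $f$-constant over $U_k-u$;
\item[c)] $f_C$ is locally acyclic with respect to $A$ outside a finite set.
\end{itemize}
Then the vanishing cycles of $A$ with respect to $f_C$ are zero at every point of $U(O)\subset U(C)$.
\end{Pp}

\begin{Pp}\label{Pp_C}
Assume (T), and assume that the center of $G$ is smooth. Let $U$ be a chart of relative dimension $n$ over $O$. Then $\Nilp_k\subset T^*U_k$ has dimension at most $n$ near any point lying over the Kostant point.
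\end{Pp}

Condition (T) is used only through Proposition~\ref{Pp_C}.

\section{Proofs}\label{Sect_proofs}

\ssec{An Euler class on an affine Springer fibre} In this subsection we work over $k$, and $p$ is arbitrary.

\sssec{} \label{Sect_ss}
Every $\zeta\in\fg^*$ vanishes on the Lie algebra of the unipotent radical of some Borel subgroup. Indeed, $\zeta$ defines a section of the bundle with fibre $\fn^*$ on the flag variety. This bundle has the same Chern roots as the tangent bundle, so its Euler number is $|W|\ne0$.

The restriction of $\zeta$ to such a Borel subalgebra gives an element of $\ft^*$. Its $W$-orbit depends only on $\zeta$, because any two Borel subgroups contain a common maximal torus. The orbit is $\{0\}$ exactly when $\zeta$ is nilpotent.

\sssec{} Let $\xi\in\fg^*[[t]]dt$. For a point $h=\gamma G[[t]]$ of the affine Grassmannian $\Gr$, set $L_h=\Ad(\gamma)\fg[[t]]$. Define
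$$
\Gr_\xi=\{h\in\Gr\mid\Res\langle\xi,L_h\rangle=0\},\qquad
\tau(h)=\Res\langle\xi,\gamma'\gamma^{-1}\rangle\;\;\mbox{ for }h\in\Gr_\xi,
$$
where $\gamma'=d\gamma/dt$. Another choice of $\gamma$ changes $\gamma'\gamma^{-1}$ by an element of $L_h$. So $\tau$ is a regular function on the closed subset $\Gr_\xi$.

For a dominant coweight $\lambda$, let $\Gr^\lambda$ be the $G[[t]]$-orbit of $t^\lambda$ and $d$ its dimension. Let $\cN$ be the vector bundle of rank $d$ on $\Gr^\lambda$ with fibres $L_h/(L_h\cap\fg[[t]])$. Pairing with $\xi$ gives a section $l_\xi$ of $\cN^*$, with zero set $\Sigma=\Gr_\xi\cap\Gr^\lambda$.

\begin{Lm}\label{Lm_Euler}
Assume $\xi(0)$ is not nilpotent. Then there are $\lambda$ and $\tau_0\in k^*$ such that $Z=\{h\in\Sigma\mid\tau(h)=\tau_0\}$ has the following properties. It is open and closed in $\Sigma$, it is projective, and the localized top Chern class of $(\cN^*,l_\xi)$ has positive degree on $Z$.
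\end{Lm}
\begin{proof}
After a conjugation, $\xi(0)$ vanishes on $\fn$. Let $\eta\ne0$ be its restriction to $\ft$.

Let $h=gt^\mu\in\Gr_\xi$ with $g\in G[[t]]$, and set $\zeta=g(0)^{-1}\xi(0)$. Then $\tau(h)=\zeta(d\mu)$, and $\zeta(e_\alpha)=0$ whenever $\langle\alpha,\mu\rangle<0$. Apply Section~\ref{Sect_ss} to the Levi subgroup centralizing $\mu$, which fixes $d\mu$. After a conjugation by this subgroup, $\zeta$ vanishes on all root spaces of a Borel subgroup containing $T$. Hence
\begin{equation}\label{tau_values}
\tau(h)\in\{\eta(d(w\mu))\mid w\in W\}.
\end{equation}

The $d\mu$ span $\ft$. So we may choose $\lambda$ minimal among the dominant coweights for which some $\eta(d(w\lambda))$ is nonzero. Let $\tau_0$ be such a value. By (\ref{tau_values}), $\tau$ takes finitely many values on $\Gr_\xi\cap\overline{\Gr}{}^\lambda$, and it vanishes outside $\Gr^\lambda$. This gives the first two properties.

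Extend $\eta$ by zero on the root spaces, and put $\xi_\epsilon=\eta\,dt+\epsilon(\xi-\eta\,dt)$ for $\epsilon\in\AA^1$. Formula (\ref{tau_values}) holds for all $\xi_\epsilon$ with the same $\eta$. So the corresponding sets $Z_\epsilon$ form an open and closed part of the zero set in $\Gr^\lambda\times\AA^1$, and this part is projective over $\AA^1$. The degree is therefore independent of $\epsilon$ (\cite{Fu}, Sections~10.2 and 14.1).

For $\epsilon=0$ the section is $T$-invariant. The fixed points in $Z_0$ are the $t^\mu$ with $\mu\in W\lambda$ and $\eta(d\mu)=\tau_0$. At such a point, the tangent space to $\Gr^\lambda$ and the fibre of $\cN^*$ have the same weights. They are the roots $\alpha$ with $\langle\alpha,\mu\rangle>0$, each with multiplicity $\langle\alpha,\mu\rangle$. By equivariant localization \cite{EG}, each fixed point contributes $1$ to the degree. There is at least one such point.
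\end{proof}

\ssec{Proof of Proposition~\ref{Pp_A}} Replacing $f$ by $f-c$, we may assume $c=0$. Fix $0\ne\pi\in\fm$, $a\in k^*$, and $u\in U(k)$ with $f(u)=0$ and $df_u\notin\Nilp$. Since $df_u\ne0$, we may assume $f$ smooth.

For a $U$-scheme $Y$, write $Y_u$ for its fibre over $u$ and set $Y^\pi=Y\times_UU^{0,\pi}$. Define $\Phi_Y:\Shv(Y_C)\to\Shv(Y_u)$ by
$$
\Phi_Y(B)=\pr_!\big(\Psi_{Y^\pi}(B)|_{Y_u\times\AA^1}\otimes\cL_\psi(as)\big).
$$
For maps $g$ of $U$-schemes, $\Phi$ inherits from $\Psi$ its compatibilities with $g^*$ and $g_!$. By Fourier inversion, it suffices to prove that the complex of vector spaces $\Phi_U(F)$ is zero.

We use the following observation.
\begin{itemize}
\item[(S)] Suppose $B$ is a pull-back under a map $q:Y\to\cZ$ over $O$, and $(q,f):Y\to\cZ\times\AA^1$ is smooth at $h\in Y_u$. Then $\Phi_Y(B)_h=0$.
\end{itemize}
Indeed, $Y^\pi\to\cZ$ is then smooth along $h\times\AA^1$, so $\Psi_{Y^\pi}(B)$ is constant on this line.

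If $df_u$ is not a Higgs field, (S) applies to $U\to\Bun_G$ and we are done. So let $df_u=\xi$ be a Higgs field, and choose $x\in X(k)$ where its value is not nilpotent. Lift $x$ to an $O$-point, still denoted $x$. Choose an open neighbourhood $X^\circ\subset X_O$ with an \'etale coordinate $t$ whose zero scheme is $x$. Trivialize $P_u$ on the formal disc at $x$, and take $\lambda,\tau_0,Z$ as in Lemma~\ref{Lm_Euler}.

\step{1} Let $\bar\cH$ be the scheme, proper over $U\times X^\circ$, classifying $(y,x')$ and a modification $P'$ of $P_y$ at $x'$ of type $\le\lambda$. Let $\cH\subset\bar\cH$ be the open part where the type is $\lambda$. Let $q:\bar\cH\to\Bun_G$ be the map given by $P'$. The map $(q,x'):\cH\to\Bun_G\times X^\circ$ is smooth. Write $\cH_x\subset\cH$ for the locus $x'=x$. Its fibre over $u$ is $\Gr^\lambda$.

Let $h=\gamma G[[t]]\in\Gr^\lambda$. Let $v$ be a tangent vector to $\cH_k$ at $h$ along which $P'$ does not deform, and put $z=dt(v)$. If $e$ is the chosen frame of $P_u$, then $e\gamma$ is a frame of $P'$. The deformation of $P_u$ along $v$ has a frame
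$$
e\gamma(t)(1+\epsilon b)\gamma(t-\epsilon z)^{-1}=e\big(1+\epsilon(\Ad(\gamma)b+z\gamma'\gamma^{-1})\big),\qquad \epsilon^2=0,
$$
for some $b\in\fg[[t]]$. With the appropriate sign convention for Serre duality, this gives
\begin{equation}\label{df}
df(v)=\Res\langle\xi,\Ad(\gamma)b\rangle+z\Res\langle\xi,\gamma'\gamma^{-1}\rangle.
\end{equation}
All pairs $(b,z)$ occur, because $U\to\Bun_G$ is smooth. So $(q,x',f)$ is smooth at $h$ if $h\notin\Sigma$. If $h\in\Sigma$, then $df(v)=\tau(h)dt(v)$ for all such $v$.

\step{2} In this proof $\IC$ denotes the intersection complex on the generic fibre of a Hecke correspondence, shifted to be $\Qlb$ on the open stratum. Let $F'$ be the result of applying to $F$ the Hecke functor at $x$ given by the modifications of type $\le-w_0\lambda$. It is $F$ tensored with a complex of vector spaces, so it is again an eigen-sheaf. Set
$$
M_0=\Phi_{\cH_x}(q^*F')\in\Shv(\Gr^\lambda).
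$$
By (S), $M_0$ is supported on $\Sigma$. We claim that
\begin{equation}\label{vanish}
\RG(Z,M_0)=0.
\end{equation}

Let $\Delta=\{(x',z)\in X^\circ\times\AA^1\mid t(x')=\pi z\}$. It is smooth over $O$, with special fibre $\AA^1$. Let $\bar\cH_\Delta$ be the base change of $\bar\cH$ to $\Delta$, and set
$$
M=\Phi_{\bar\cH_\Delta}(\IC\otimes q^*F')\in\Shv(\overline{\Gr}{}^\lambda\times\AA^1).
$$
By properness and the Hecke property, the direct image of $M$ on $\AA^1$ is a shift of $\Phi_{U\times\Delta}(F'\boxtimes E_C^V)$ for a representation $V$. The local system $E^V$ is defined on $X_O$, and $\Delta_k$ maps to the point $x$. Hence this direct image is constant. By (S) with $\cZ=\Bun_G\times\Delta$, the complex $M$ vanishes over $\Gr^\lambda-\Sigma$.

Let $h\in\Sigma$. The projection $\cH\times_{\Bun_G}\cH_x\to\cH$ is smooth, and it has the diagonal section over $\cH_x$. Extend this section to an \'etale neighbourhood $\cH'$ of $h$. We get a map $r:\cH'\to\cH_x$, compatible with $q$, which is the given \'etale map on $t=0$. The map $(r,t):\cH'\to\cH_x\times\AA^1$ is \'etale at $h$.

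Write $f=f\circ r+tg$. Applying (\ref{df}) to the vector with $dr(v)=0$ and $dt(v)=1$, we get $g(h)=\tau(h)$. Consider
$$
(\cH'_\Delta)^\pi\to(\cH_x)^\pi\times\AA^1,\qquad(h',z,s)\mapsto(r(h'),\,s-zg(h'),\,z).
$$
It is a base change of $(r,t)$, so it is \'etale over $h$. It is also compatible with $q$. Smooth base change now shows that the natural map $M|_{z=0}\to M_0$ is invertible at $h$, and that
$$
M|_{h\times\AA^1}\cong(M_0)_h\otimes\cL_\psi(a\tau(h)z).
$$
So $M\otimes\cL_\psi(-a\tau_0z)$ is constant on the fibres of $Z\times\AA^1\to Z$. It follows that $M|_{Z\times\AA^1}\cong M_0|_Z\boxtimes\cL_\psi(a\tau_0z)$.

By Lemma~\ref{Lm_Euler}, $Z$ is open and closed in $\Sigma\cup(\overline{\Gr}{}^\lambda-\Gr^\lambda)$. So $M|_{Z\times\AA^1}$ is a direct summand of $M$. Thus $\RG(Z,M_0)\otimes\cL_\psi(a\tau_0z)$ is a direct summand of a constant complex on $\AA^1$. Since $a\tau_0\ne0$, this proves (\ref{vanish}).

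\step{3} Let $\bar\cW\to\cH_x$ classify the modifications $P''$ of $P'$ at $x$ of type $\le-w_0\lambda$. Let $F''$ be the pull-back of $F$ under the map given by $P''$. Then $q^*F'$ is the direct image of $\IC\otimes F''$. The open stratum $\cW$ is smooth over $\cH_x$ and has the section $\delta$ given by $P''=P_y$. Over $\Gr^\lambda$ the normal bundle of $\delta$ is $\cN$, by the computation of Step~1 with $z=0$.

Let $\mathcal I$ be the ideal of $\delta$, and let $\cW^\flat=\Spec_{\cW}\mathcal O[\mathcal I/\pi]$ be the dilatation. In \'etale coordinates centered at $\delta$, it is the base change of $\cW$ under multiplication by $\pi$. The projection $\nu:\cW^\flat\to\cH_x$ is smooth, its generic fibre is $\cW_C$, and $\cW^\flat_u=\cN$. The section $\delta$ lifts to $\cW^\flat$ and induces the zero section of $\cN$. We claim that
\begin{equation}\label{on_N}
\Phi_{\cW^\flat}(F'')\cong\Phi_U(F)\otimes\cL_\psi(-a\,l_\xi),
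\end{equation}
by an isomorphism which restricts on the zero section to the natural map
$$
\delta^*\Phi_{\cW^\flat}(F'')\to\Phi_{\cH_x}(\delta^*F'')=\Phi_U(F)\otimes\Qlb.
$$
Here $l_\xi$ is viewed as a function on $\cN$.

As in Step~2, \'etale locally near a point of $\delta$ we may lift the map given by $P''$ to a map $y'':\cW\to U$ equal to $y$ on $\delta$. Then $f(y'')-f(y)$ lies in $\mathcal I$. So it equals $\pi l$ for a function $l$ on $\cW^\flat$, and $l$ restricts to $l_\xi$ on $\cN$. We get a map of smooth $O$-schemes
$$
(\cW^\flat)^\pi\to U^\pi,\qquad(w,s)\mapsto(y''(w),\,s+l(w)),
$$
under which $F$ pulls back to $F''$. On the special fibre $y''=y$, so the map there is a translation in $s$ followed by the smooth projection. Hence the map is smooth along the special fibre. Its restriction to $\delta$ is smooth as well.

By smooth base change, $\Phi_{\cW^\flat}(F'')\otimes\cL_\psi(a\,l_\xi)$ is constant on the fibres of $\cN$, and the natural map above is invertible. These two statements do not involve the local choices. Together they give (\ref{on_N}).

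\step{4} The open immersion $\cW\subset\bar\cW$ and the restriction to $\delta$ give maps $\nu_!F''\to q^*F'\to\delta^*F''$. So we obtain
$$
\nu_!\Phi_{\cW^\flat}(F'')\to\Phi_{\cH_x}(\nu_!F'')\to M_0\to\Phi_{\cH_x}(\delta^*F'').
$$
Apply the naturality of $\nu_!\Phi\to\Phi\nu_!$ to $F''\to\delta_*\delta^*F''$. It shows that the composition is the restriction to the zero section, followed by the natural map of Step~3. By (\ref{on_N}), it is the identity of $\Phi_U(F)$ tensored with the restriction map
$$
\on{res}:\;(\Qlb)_\Sigma[-2d]=\nu_!\cL_\psi(-a\,l_\xi)\to(\Qlb)_{\Gr^\lambda}.
$$

The map $\on{res}$ is the pull-back, under the section $-a\,l_\xi$, of the analogous map on the total space of $\cN^*$. The latter is the Fourier transform of the nonzero map $\Qlb\to\delta_*\Qlb$ on $\cN$. As $\Gr^\lambda$ is connected, it is a nonzero multiple of the Thom class. So $\on{res}\in\H^{2d}_\Sigma(\Gr^\lambda)$ is a nonzero multiple of the localized top Chern class of $(\cN^*,l_\xi)$. By Lemma~\ref{Lm_Euler}, it induces a nonzero map $\H^0(Z)\to\H^{2d}_c(\Gr^\lambda)$.

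On the other hand, $M_0$ is supported on $\Sigma$, and $Z$ is open and closed in $\Sigma$. So the map
$$
\Phi_U(F)\otimes\RG(Z,\Qlb)[-2d]\to\Phi_U(F)\otimes\RG_c(\Gr^\lambda,\Qlb)
$$
factors through $\RG(Z,M_0)$, which vanishes by (\ref{vanish}). Hence $\Phi_U(F)=0$. \qed

\ssec{Altering the target of $f$} Let $U$ be a smooth affine $O$-scheme and $f:U\to\AA^1_O=\Spec O[t]$ a function. Let $A$ be a complex of $\Lambda$-modules on $U_C$ with $A[1]$ perverse, where $\Lambda$ is a finite field of characteristic $\ell$.

\sssec{} Let $L$ be a finite Galois extension of $C(t)$ with group $\Gamma$. Consider a proper semistable $O$-curve $\bar S$ with function field $L$, equipped with the action of $\Gamma$ and a map to $\PP^1_O$. We require the components of $\bar S_k$ to be smooth, and the stabilizer of each node to preserve its two branches. We call the preimage $\rho:S\to\AA^1_O$ of $\AA^1_O$ a {\it model}.

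Models are normal. By the semistable reduction theorem, every proper $O$-curve with function field $L$ is dominated by some such $\bar S$, cf. \cite{Liu}. Set $U_S=U\times_{\AA^1}S$.

\begin{Lm}\label{Lm_ULA}
There are a model $S$ and a $\Gamma$-equivariant complex $\tilde A$ on $U_S$, ULA over $S$ and with perverse fibres, with the following property. If $A$ is ULA over an open subset of $\AA^1_C$, then $\tilde A\cong\rho^*A$ equivariantly over the preimage of this subset.
\end{Lm}
\begin{proof}
Let $V\supset O[t]$ be a valuation ring of a separable closure of $C(t)$. It is the filtered colimit of the rings of affine neighbourhoods of its centers on the models. The generic fibre of $A$ is perverse. By N1) it has a ULA extension over $V$, since purely inseparable extensions do not change \'etale topoi. By N3), such an extension exists over a neighbourhood of the center of $V$ on some model.

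The space of all $V$ is quasi-compact. So one model $S$ is covered by open subsets carrying such extensions. Their fibres are perverse by N1). By N2) they glue, the result is equivariant, and it has the stated property.
\end{proof}

The pull-back of $\tilde A$ to a finer model has the same properties. Note that $A$ is ULA over a dense open subset of $\AA^1_C$, by Deligne's generic local acyclicity. For $v\in S(k)$ we write $\tilde A_v$ for the fibre of $\tilde A$ at $v$. It is a perverse sheaf on $f^{-1}(\rho(v))\subset U_k$.

\begin{Lm}\label{Lm_chain}
Assume $A$ is $f$-constant over $U'$. Then the following holds over $U'$.
\begin{itemize}
\item[i)] If $\Psi_U(A)=0$, then $\tilde A_v=0$ for all $v\in S(k)$.
\item[ii)] For $0\ne\pi\in\fm$ there is $0\ne c\in\fm$ such that $\Psi_{U^{0,\pi}}(A)$ is isomorphic to the pull-back of $\Psi(A|_{f=c})$.
\end{itemize}
\end{Lm}
\begin{proof}
Let $D$ be a component of $S_k$, $\Gamma_D$ its stabilizer, and $I_D$ the kernel of the action of $\Gamma_D$ on $D$. The local ring of $S$ at the generic point of $D$ is a valuation ring with inertia group $I_D$. Its value group is that of $O$, which is divisible. So $I_D$ is a $p$-group.

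The restriction of this valuation to $C(t)$ has residue field transcendental over $k$. It is therefore the Gauss valuation in a coordinate $s=(t-c)/\pi$ with $c,\pi\in O$. Call $D$ horizontal if $\pi$ is a unit, that is, if $D$ dominates $\AA^1_k$. Call it vertical otherwise.

Choose a $\Gamma_D$-stable affine neighbourhood $S^\circ$ of the generic point of $D$, smooth over $O$ and with $S^\circ_k\subset D$. Shrinking it, we may assume that $\tilde A\cong\rho^*A$ over $S^\circ_C$. Since $I_D$ is the inertia group, we may also assume that $s$ defines an \'etale map $S^\circ/I_D\to\AA^1_O$.

Over $S^\circ$ the complex $\tilde A$ is ULA over $O$. So its special fibre is $\Psi(\rho^*A)$. Now use \'etale base change and the direct image under the finite map $S^\circ\to S^\circ/I_D$, which is a universal homeomorphism on special fibres. We obtain a $\Gamma_D$-equivariant isomorphism between the direct summand $(\tilde A|_{S^\circ_k})^{I_D}$ and the pull-back of $\Psi_{U^{c,\pi}}(A)$.

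From now on restrict everything to $U'$. For $v\in S(k)$ with stabilizer $\Gamma_v$, let $B_v\subset\tilde A_v$ be the perverse subsheaf of $\Gamma_v$-invariants. If $v\in D$, then $I_D\subset\Gamma_v\subset\Gamma_D$.

Suppose $D$ is vertical. By assumption $\Psi_{U^{c,\pi}}(A)\cong B_D\boxtimes\Lambda$ for a perverse sheaf $B_D$. By N2) over the smooth curve $D$, the isomorphism above extends to an equivariant isomorphism $(\tilde A|_D)^{I_D}\cong B_D\boxtimes\Lambda_D$, with trivial action on $B_D$. So $B_v\cong B_D$ for all $v\in D(k)$. Thus the isomorphism class of $B_v$ is constant along chains of vertical components.

\smallskip\noindent
i) If $D$ is horizontal, $(\tilde A|_D)^{I_D}$ is ULA with zero generic fibre. So it is zero, and $B_v=0$ for $v\in D(k)$. The curve $\bar S_k$ is connected and surjects onto $\PP^1_k$. So every $v$ is joined to a horizontal component by a chain of vertical ones. Hence $B_v=0$ for all $v$, on $S$ and on every finer model.

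Given $v$, choose an $O$-point of $S$ through $v$ with trivial stabilizer. This is possible, as there are infinitely many $O$-points through $v$. Pass to a finer model of $L$ on which the $\Gamma$-conjugates of this point have distinct reductions. Its reduction $v'$ there has trivial stabilizer. So $\tilde A_v=\tilde A_{v'}=B_{v'}=0$.

\smallskip\noindent
ii) Choose $S$ having a component $D$ which induces the Gauss valuation in $t/\pi$. Choose an $O$-point through $D$ with trivial stabilizer, lying over some $c\ne0$ near which $A$ is ULA. Refine the model as in i). The reduction $v'$ is joined to $D$ by vertical components. So $\Psi(A|_{f=c})\cong\tilde A_{v'}=B_{v'}\cong B_D$.
\end{proof}

\sssec{Proof of Proposition~\ref{Pp_B}} Take $S$ and $\tilde A$ as in Lemma~\ref{Lm_ULA}. By Lemma~\ref{Lm_chain}~i), $\tilde A_k$ is supported on $u\times\rho^{-1}(f(u))$. This scheme maps to $S_k$ by a closed immersion. So the direct image of $\tilde A_k$ on $S_k$ is ULA over $S_k$, that is, locally constant. It vanishes generically on the horizontal components, and every connected component of $S_k$ contains one of these. Hence $\tilde A_k=0$. By (\ref{proj}),
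\begin{equation}\label{all_B}
\Psi_{U_S}(\tilde A_C\otimes f^*B)=0\quad\mbox{for every constructible $B$ on $S_C$.}
\end{equation}

Let $Q\subset\AA^1(C)$ be a finite set outside which $A$ is ULA and $\rho_C$ is \'etale. Let $A^\circ$ be the extension by zero of the restriction of $A$ to $U_C-f^{-1}(Q)$. By (\ref{all_B}) and the properness of $\rho$, we have $\Psi_U(\rho_*\rho^*A^\circ)=0$. The open immersion in question is affine, so $A^\circ[1]\to\rho_*\rho^*A^\circ[1]$ is an injection of perverse sheaves. Therefore $\Psi_U(A^\circ)=0$. With a), this gives $\Psi_U(A|_{f=c})=0$ for all $c\in Q$.

Let $c\in Q\cap O$, and choose a $C$-point of $S$ over $c$. Since $\tilde A$ is ULA and has the same geometric generic fibre as $A$, its fibre at this point is the complex of nearby cycles of $A$ with respect to $f_C-c$. By (\ref{all_B}) for a skyscraper $B$, the functor $\Psi_U$ kills this complex too. So it kills the complex of vanishing cycles. By c), the latter is a direct sum of skyscrapers. A nonzero skyscraper at a point of $U(O)$ is not killed by $\Psi_U$, and the claim follows. \qed

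\ssec{Proofs of the theorems} The following lemma allows us to pass to finite coefficients.

\begin{Lm}\label{Lm_mod}
Let $U$ be a smooth affine $O$-scheme with a function $f$, and let $F\in\Shv(U_C)$. Let $F_1$ be a perverse subsheaf of a perverse cohomology object of $F$. Let $A[1]$ be the reduction of a torsion-free perverse lattice in $F_1$. If $\Psi_U(F)=0$, or if $F$ is $f$-constant over $U'$, then the same holds for $A$. The vanishing cycles of $A$ and of $F_1$ with respect to $f_C$ have the same support.
\end{Lm}
\begin{proof}
To be $f$-constant over $U'$ means that the Fourier transform in $s$ of each $\Psi_{U^{c,\pi}}$ vanishes on $(U'\cap\{f=c\}_k)\times\Gm$. So each condition in the lemma is the vanishing of functors $\Theta$ which are t-exact up to a shift and commute with change of coefficients. By exactness, $\Theta(F)=0$ implies $\Theta(F_1)=0$.

Let $F_0$ be the lattice; we may assume its ring of coefficients contains the values of $\psi$. Up to the shift, the derived reduction of $\Theta(F_0)$ is perverse. So $\Theta(F_0)$ is a torsion-free perverse sheaf. Hence $\Theta(F_1)$, $\Theta(F_0)$ and $\Theta(A)$ vanish simultaneously.
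\end{proof}

\sssec{Proof of Theorem~\ref{Thm_main}} Let $R$ be the ring of Witt vectors. It suffices to find a nonzero eigen-sheaf. Indeed, any two components of $\Bun_G$ are related by a Hecke functor, so an eigen-sheaf vanishing on one component vanishes on all.

\step{1} Take $F$ and $F_1$ as in Theorem~\ref{Thm_zero}, and set $K=\Psi(F)$. It is perverse if $E$ is irreducible.

We recall from (\cite{GR}, Sections~4 and 6) why $K$ is an $E$-Hecke eigen-sheaf; no hypothesis on $p$ enters. The Hecke functors are defined over $O$. Their kernels are ULA and properly supported over $\Bun_G\times X^I$, so they preserve colimits of complexes ULA over $O$. By the equivalence N1), the Hecke isomorphisms of $F$ and their compatibilities extend uniquely over $O$. Restricting them to $k$ gives the Hecke property of $K$.

\step{2} Assume the center of $G$ is smooth. We show that $K\ne0$. Choose a chart $U$ of relative dimension $n$ and $\tilde u\in U(O)$ over $P_0$, with reduction $u$. By Proposition~\ref{Pp_C}, the point $(u,\chi)$ has an open neighbourhood $\Nilp^\circ\subset\Nilp_k$ of dimension at most $n$.

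Embed $U$ in $\AA^N_O$ with coordinates $x_i$ vanishing at $\tilde u$. Choose a linear function $f_0$ whose differential at $\tilde u$ is $\chi$. Let $\mathcal P$ be the space of polynomials over $k$ with monomials of degrees $2$ and $3$ only. Their differentials span the cotangent space at every $u'\in U(k)$ other than $u$. Indeed, if $x_i(u')\ne0$, use the polynomials $x_i^2(x_j-x_j(u'))$. Hence
$$
\{(g,u')\in\mathcal P\times(U_k-u)\mid d(f_0+g)_{u'}\in\Nilp^\circ\}
$$
has dimension at most $\dim\mathcal P$, and its fibre over a general $g$ is finite.

Lift the coefficients of such a $g$ to $O$, and set $f=f_0+g$. Then $df_{\tilde u}=\chi$, and $u$ is an isolated point of the special fibre of the closed set $(df)^{-1}(\Nilp)\subset U$. Shrinking $U$ around $u$, we may assume that this set has special fibre $\{u\}$ and finite generic fibre.

Suppose $K=0$. Let $A$ be attached to the shifted pull-back of $F_1$ as in Lemma~\ref{Lm_mod}. By that lemma, $A$ satisfies a) of Proposition~\ref{Pp_B}. It satisfies b) by Proposition~\ref{Pp_A}. It satisfies c) because $F_1$ has nilpotent singular support. So the vanishing cycles of $A$, and hence of $F_1$, are zero at $\tilde u_C$.

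But $\tilde u_C$ is an isolated point of the intersection of the graph of $df$ with the singular support of the perverse sheaf $F_1$. By the Milnor formula in characteristic zero (\cite{KS}; cf. also \cite{Sa}, Theorem~5.9), the dimension of the vanishing cycles there is the local intersection number of the graph with the characteristic cycle. This cycle is effective, and its support is the singular support. So the number is positive, a contradiction.

\step{3} In general, write the center of $G$ as $Z_0\times Z_1$, with $Z_0$ finite connected and $Z_1$ smooth. Embed $Z_0$ in a torus $T_0$, and set
$$
G'=(G\times T_0)/Z_0,\qquad T_1=G'/G=T_0/Z_0.
$$
The group $G'$ satisfies (T), and its center $Z_1\times T_0$ is smooth. The dual isogeny $\check G'\to\check G\times\check T_0$ has a finite central $p$-group as kernel. Since $\H^2(X,\mathbb Z/p)=0$, the pair formed by $E$ and the trivial $\check T_0$-local system lifts to a $\check G'$-local system $E'$. It is irreducible if $E$ is.

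Let $K'$ be the eigen-sheaf for $E'$ given by Steps 1 and 2, and let $K$ be its pull-back to $\Bun_G$. The Satake sheaves of $G'$ attached to representations of $\check G$ are those of $G$. So $K$ is an $E$-Hecke eigen-sheaf by proper base change.

The action map $m:\Bun_G\times\Bun^0_{T_0}\to\Bun_{G'}$ is a base change of $\Bun^0_{T_0}\to\Bun_{T_1}$. The latter maps onto $\Bun^0_{T_1}$, as the product of an isogeny of abelian varieties and a gerbe. An isogeny is a composition of a universal homeomorphism and an \'etale map. So $m^*$ is t-exact, and the image of $m$ is a union of components. Thus $m^*K'\ne0$.

A translation by a $k$-point of $\Bun_{T_0}$ is a composition of Hecke functors at points of $X$ attached to characters of $\check G'$. So it preserves $K'$ up to isomorphism. Hence the restriction of $m^*K'$ to each closed fibre over $\Bun^0_{T_0}$ is isomorphic to $K$, and $K\ne0$. If $K'$ is perverse, then on each chart of $\Bun_G$ the restriction to a general fibre is perverse up to a fixed shift. The same then holds for $K$. \qed

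\sssec{Proof of Theorem~\ref{Thm_SS}} Let $U\to\Bun_G$ be smooth, with $U$ affine over $k$. Let $K_1$ be a perverse subsheaf of a perverse cohomology object of $K|_U$, and $A[1]$ the reduction of a torsion-free lattice in $K_1$. The singular support of $K_1$ is contained in that of $A$. By (\cite{Be}, Theorem~1.5), the latter can be tested by functions on Zariski open subsets. So, shrinking $U$, let $f$ be a function such that $df$ does not meet $\Nilp_k$. We must show that the vanishing cycles $\phi_f(A)$ along $f=0$ are zero.

Take $R=k[[\pi]]$ and extend scalars to $O$. By Proposition~\ref{Pp_A} and Lemma~\ref{Lm_mod}, $A_C$ is $f$-constant over $U$. The complex $\Psi_{U^{0,\pi}}(A_C)$ is Verdier's specialization of $A$ along $f=0$. So its restriction to $s=0$ is $A|_{f=0}$ (\cite{Ve}, Section~8). For $0\ne c\in\fm$, the map $c:\Spec O\to\AA^1_k$ is dominant and centered at $0$. By N1), $\Psi(A_C|_{f=c})$ is then the complex $\psi_f(A)$ of nearby cycles.

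Now Lemma~\ref{Lm_chain}~ii) shows that $A|_{f=0}$ and $\psi_f(A)$ are isomorphic. In the triangle $A|_{f=0}\to\psi_f(A)\to\phi_f(A)$ all three terms are therefore perverse, and the first two have the same length. So $\phi_f(A)=0$. \qed

\ssec{Proof of Proposition~\ref{Pp_C}} We work over $k$. Let $B^-$ be the Borel subgroup with Lie algebra $\fb^-$. Consider the proper map
$$
\sigma:G\times^{B^-}(\fg/\fb^-)^*\to\fg^*,
$$
whose image is the set of nilpotent elements.

The fibre over $\chi$ is a closed subset of the flag variety, stable under $2\check\rho(\Gm)$. Its only fixed point is $B^-$, since every other Borel subgroup containing $T$ contains a simple root subgroup. A nontrivial $\Gm$-orbit in the flag variety has two distinct limit points. So the fibre is a single point. By Lemma~\ref{Lm_roots}, $\sigma$ is unramified at this point.

Hence $\sigma$ is a closed immersion over an open neighbourhood of $\chi$. The largest open subset $\mathcal U\subset\fg^*$ over which $\sigma$ is a closed immersion is stable under $G\times\Gm$. Let $\Nilp^\circ\subset\Nilp_k$ be the locus of Higgs fields with all values in $\mathcal U$, with its reduced structure. It is open because $X$ is proper, and it contains the points over the Kostant point.

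On $X\times\Nilp^\circ$ the universal Higgs field $\xi$ lifts through $\sigma$. This gives a reduction of the universal torsor $P$ to $B^-$ such that $\xi$ vanishes on $\fb^-_P$. We conclude by the argument of \cite{Gi}. A tangent vector to $\Nilp^\circ$ induces a class in $\H^1(X,\fg_P)$ which comes from $\H^1(X,\fb^-_P)$, and so is killed by $\xi$. Thus the Liouville form of $T^*U_k$ vanishes on the smooth locus of $\Nilp^\circ$, and so does its differential. This dense locus is therefore isotropic, and has dimension at most $n$. \qed

\appendix
\section{Computations with root systems}\label{App}

\ssec{} The first lemma is used in the proof of Proposition~\ref{Pp_C}.

\begin{Lm}\label{Lm_roots}
Assume (T), and assume that the center of $G$ is smooth. If $0\ne v\in\fn$, then $\chi([v,\fb^-])\ne0$.
\end{Lm}
\begin{proof}
Let $\fg=\oplus\fg_m$ be the grading by height. We must show, for $m\ge1$, that the pairing $\chi([\cdot,\cdot]):\fg_m\times\fg_{1-m}\to k$ has no kernel in $\fg_m$. For $m=1$ this says that the differentials of the simple roots are linearly independent, which is the smoothness of the center.

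For $m\ge2$ the question depends only on the root system, which we may assume irreducible. Write $[e_\alpha,e_\beta]=N_{\alpha,\beta}e_{\alpha+\beta}$. The matrix of the pairing is indexed by the roots $\beta$ of height $m$ and $\gamma$ of height $m-1$. Its entry is $N_{\beta,-\gamma}$ if $\alpha=\beta-\gamma$ is a simple root, and zero otherwise. Here $N_{\beta,-\gamma}=\pm1$ unless $\beta+\gamma$ is a root.

Suppose $p$ is good. Normalize the squared lengths of the roots to lie in $\{1,2,3\}$, with the short roots of length $1$. They are invertible in $k$. By (\cite{Ca}, Theorem~4.1.2),
$$
|\beta|^2N_{\beta,-\gamma}=|\alpha|^2N_{-\gamma,-\alpha}.
$$
So our claim is the surjectivity of $\on{ad}(e):\fg_{1-m}\to\fg_{-m}$, where $e=\sum|\alpha|^2e_{-\alpha}$, summed over the simple roots. For good $p$ this is (\cite{Sp}, Proposition~2.2 and Theorem~2.6).

Suppose the type is $B_n$. In the usual basis $\epsilon_1,\ldots,\epsilon_n$, put $\epsilon_{n+1}=0$ and $\epsilon_{2n+2-j}=-\epsilon_j$. The positive roots are $(i,j)=\epsilon_i-\epsilon_j$ with $1\le i<j\le2n+1-i$, and $(i,j)$ has height $j-i$. Given $0\ne v\in\fg_m$, let $\beta=(i,i+m)$ be the root occurring in $v$ with the smallest $i$. Set $\gamma=(i,i+m-1)$. A root exceeding $\gamma$ by a simple root has first index at most $i$. So only $\beta$ contributes to $\chi([v,e_{-\gamma}])$. The roots $\beta$ and $\gamma$ are not both short, so $N_{\beta,-\gamma}=\pm1$, and the contribution is nonzero.

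Suppose the type is $G_2$, with short simple root $a$ and long simple root $b$. There is one root $\beta$ of each height $2,\ldots,5$. Take for $(\beta,\gamma)$ the pairs
$$
(a+b,\,b),\quad(2a+b,\,a+b),\quad(3a+b,\,2a+b),\quad(3a+2b,\,3a+b).
$$
The corresponding entries are $\pm1,\pm2,\pm1,\pm1$. They are nonzero for $p=3$.
\end{proof}

\ssec{} The second lemma serves only for the comparison with earlier work. The hypotheses of (\cite{AGKRRV}, Section~14.4.1), assumed in \cite{GR} and in both regimes of \cite{OAI}, include the following two.
\begin{itemize}
\item[H1)] There is a nondegenerate invariant symmetric form $\kappa$ on $\fg$ which is nondegenerate on the center of the Lie algebra of every Levi subgroup.
\item[H2)] The centralizer of every semisimple element of $\fg$ is a Levi subgroup.
\end{itemize}

\begin{Lm}\label{Lm_hyp}
If H1) and H2) hold, then $p$ does not divide $|W|$.
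\end{Lm}
\begin{proof}
Suppose $p$ divides $|W|$. By the classification, either $G$ has a Levi subgroup $M$ of type $A_{p-1}$, or $p=3$ and $G$ has a factor $G_2$. In the second case, the derivative of the fundamental coweight dual to the short simple root has centralizer of type $A_2$ in $G_2$. This contradicts H2).

In the first case, invariance gives $\kappa(d\check\alpha,\cdot)=c_\alpha\,d\alpha$ on $\ft$, with $c_\alpha\ne0$. So the differentials of the roots of $M$ and those of its coroots span spaces of the same dimension $r$. By H1), the span of the $d\check\alpha$ meets its orthogonal complement $\cap_\alpha\ker d\alpha$ trivially. Hence $r$ is the rank modulo $p$ of the Cartan matrix of $A_{p-1}$, which is $p-2$.

So both the root lattice and the coroot lattice of $M$ have index divisible by $p$ in their saturations. The product of these indices divides the determinant of the Cartan matrix, which equals $p$. This is a contradiction.
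\end{proof}

\end{document}
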